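# Unramified base change for $\mathrm{GL}_n(\mathfrak o)$: Shintani lifting for easy groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a linear algebraic group over $\mathbb F_q$ in which every element lies in the identity component of its centralizer. We prove that, for every $m$, Shintani's character identity defines a bijection between the irreducible characters of $G(\mathbb F_q)$ and the Frobenius-stable irreducible characters of $G(\mathbb F_{q^m})$. This gives unramified base change for all irreducible smooth representations of $\mathrm{GL}_n(\mathfrak o)$, where $\mathfrak o$ is the valuation ring of any non-Archimedean local field. We put these representations in a standard form that base change preserves, and deduce that their dimensions are given by universal polynomials in $q$.

**1.** Let $\mathfrak o$ be a complete discrete valuation ring, with maximal ideal $\mathfrak p$ and residue field $\mathbb F_q$ of characteristic $p$. Let $\mathfrak o_m$ be its unramified extension of degree $m$. Shintani [21] lifted each irreducible character of $\mathrm{GL}_n(\mathbb F_q)$ to $\mathrm{GL}_n(\mathbb F_{q^m})$ by means of a twisted character identity. His proof depends on Green's work [12]. We prove the same statement for the compact groups $\mathrm{GL}_n(\mathfrak o)$ and $\mathrm{GL}_n(\mathfrak o_m)$, whose characters have no known classification.

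This is a case of the lifting problem for algebraic groups, studied since Gyoja [13]. Boyarchenko and Drinfeld [5, 1.3] ask when such a group has natural, transitive base change maps, and when these are bijective.

Let $G$ be a connected linear algebraic group over $\mathbb F_q$, with Frobenius map $F$, and put $G_m=G(\mathbb F_{q^m})$. By Lang's theorem, any $x\in G_m$ has the form $a^{-1}F(a)$. The element $\mathrm N_mx=F^m(a)a^{-1}$ lies in $G_1$ and is well defined up to conjugacy. Following [4], call $G$ *easy* if each geometric point lies in the identity component of its centralizer.

**Lifting Theorem.** *Let $G$ be easy, let $\rho$ be an irreducible character of $G_1$ and let $m\ge1$. Let $\phi$ be the Frobenius element of $\mathrm{Gal}(\mathbb F_{q^m}/\mathbb F_q)$.*

1. *There is a unique $F$-stable irreducible character $\rho_m$ of $G_m$ having an extension $\tilde\rho_m$ to $G_m\rtimes\mathrm{Gal}(\mathbb F_{q^m}/\mathbb F_q)$ such that, for a constant $\varepsilon=\pm1$,*
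$$\tilde\rho_m(x\phi)=\varepsilon\,\rho(\mathrm N_mx),\qquad x\in G_m .$$
2. *The map $\rho\mapsto\rho_m$ is a bijection onto the set of $F$-stable irreducible characters of $G_m$.*
3. *If $n$ divides $m$, then $\rho_m$ is the lift of $\rho_n$ relative to $F^n$.*

The theorem applies to the unit group of every finite $\mathfrak o$-algebra $A$, and there we say more. Each irreducible representation of $A^\times$ has the form
$$\mathrm{Ind}_{B^\times}^{A^\times}(\kappa\otimes\sigma),$$
where $B$ is a subalgebra, $\kappa$ is irreducible on $1+\mathrm{rad}\,B$, and $\sigma$ comes from a product of finite general linear groups. One lifts it by lifting $\kappa$ and $\sigma$ (6.5 Theorem). A hook formula for the dimensions follows (6.6 Corollary). There is no restriction on $p$ or $m$.

**2.** We review what was known. Kawanaka [17] treated finite unitary groups. For reductive groups, and for $m$ prime to the group order, see [13]. Shoji [22] studied the descent for general connected groups. Some hypothesis on $G$ is needed, since the theorem fails for $\mathrm{SL}_2$ in odd characteristic.

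The closest results concern unipotent groups. Boyarchenko constructed base change maps for algebra groups (see [5, 1.3]) and developed the character theory of easy unipotent groups [4]. Deshpande [10], [11] related Shintani descent to character sheaves for groups with unipotent or solvable identity component. Recent work includes [1], on supercharacters, and [19], which shows that unipotent groups with trivial $\mathbb L$-packets are easy. To our knowledge, the lifting was open for $\mathrm{GL}_n(\mathfrak o/\mathfrak p^e)$, which is neither reductive nor solvable when $n,e\ge2$.

The standard form resembles the simple types of Bushnell and Kutzko [7]. For algebra groups and certain solvable unit groups, induction theorems of this kind are due to Halasi [14]. For $\mathrm{GL}_n(\mathfrak o/\mathfrak p^e)$, detailed results exist for $n=2$ [20], for $e=2$ [23], for $n=3$ under restrictions on $p$ [2], and for regular representations [24].

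Onn [20] conjectured that, for the automorphism group of a finite $\mathfrak o$-module of given type, the dimensions of the irreducible representations and their multiplicities are given by polynomials in $q$. We show that all the dimensions come from one finite list of polynomials, depending only on the type. We prove nothing about the multiplicities.

**3.** The method comes from Bushnell and Henniart [6, §§4–5]; an earlier form is in Kottwitz [18]. In [6], inner forms are realized by different Frobenius operators on one group over the completed maximal unramified extension. A character value becomes a sum over the cosets fixed by a commuting pair, consisting of a Frobenius operator and a group element. A conjugation of Lang type multiplies the first by a power of the second. The fixed cosets do not change, so one sum computes characters of two groups.

We apply this to a commuting pair of Frobenius operators (section 1). It gives a symmetric pairing between characters of $G_m$ and of $G_n$. When $G$ is easy, the same conjugation shows that a character pairs with itself to give $1$.

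If one character is held fixed, it becomes a local system, and the trace formula controls the pairing as $m$ varies (section 2). In section 3 we show that the absolute value of the pairing has a period independent of the fixed character. This spreads the case $m=n$ along an arithmetic progression. A congruence, coming from a cyclic symmetry, then proves an integrality statement in every degree (section 4). Section 5 concerns finite rings and is independent of what precedes it. The main results are deduced in section 6.

## 1. Commuting pairs

In sections 1–4, $G$ is a connected linear algebraic group over $\mathbb F_q$, identified with its group of $\overline{\mathbb F}_q$-points. We attach to each $F$-stable character a function of two commuting variables.

**1.1.** Let $\Gamma=G\rtimes\langle\phi\rangle$, where $\phi$ now has infinite order and $\phi g\phi^{-1}=F(g)$. Elements of $G\phi^m$ have *degree* $m$. For $m\ge1$, the centralizer of $\phi^m$ is $\Gamma_m=G_m\rtimes\langle\phi\rangle$.

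By Lang's theorem, an element $\alpha$ of degree $m\ge1$ has the form $a^{-1}\phi^ma$, with $a\in G$ unique up to left multiplication by $G_m$. If $f$ is a class function on $\Gamma_m$ and $\beta\in\Gamma$ commutes with $\alpha$, put
$$f(\alpha,\beta)=f(a\beta a^{-1}).$$
This depends only on the $G$-conjugacy class of the pair.

Let $X_m$ be the set of $F$-stable irreducible characters of $G_m$. An *extension* $\tilde\chi$ of $\chi\in X_m$ always means an extension to $\Gamma_m/\langle\phi^m\rangle$. Extensions exist, and differ by the characters $\zeta^{\deg}$ with $\zeta^m=1$. We identify a character of $G_1$ with its unique extension.

Put $D_\chi=|G_m|/\chi(1)$. For $\beta,\beta'\in\Gamma_m$, the Schur relations give
$$\sum_{h\in G_m}\overline{\tilde\chi(\beta h)}\,\tilde\chi(\beta'h)=D_\chi\,\tilde\chi(\beta^{-1}\beta'),\tag{1.1.1}$$
$$\sum_{h\in G_m}\tilde\chi(h^{-1}\beta h\beta')=D_\chi\,\tilde\chi(\beta)\,\tilde\chi(\beta').\tag{1.1.2}$$
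We also use a standard fact of Clifford theory. If one extension is chosen for each $\chi\in X_m$, their restrictions to $G_m\phi$ form an orthonormal basis of the $G_m$-invariant functions on that coset.

**1.2.** Let $\chi\in X_m$ and $\eta\in X_n$. Define
$$S(\tilde\chi,\tilde\eta)=\sum_{(\alpha,\beta)}\frac{\tilde\chi(\alpha,\beta)\,\tilde\eta(\beta,\alpha)}{|Z_G(\alpha,\beta)|},$$
summed over the $G$-classes of commuting pairs of degrees $(m,n)$. We may normalize either $\alpha=\phi^m$ or $\beta=\phi^n$, so
$$S(\tilde\chi,\tilde\eta)=\frac1{|G_m|}\sum_{\beta\in G_m\phi^n}\tilde\chi(\beta)\,\tilde\eta(\beta,\phi^m)=\frac1{|G_n|}\sum_{\alpha\in G_n\phi^m}\tilde\chi(\alpha,\phi^n)\,\tilde\eta(\alpha).\tag{1.2.1}$$
The pairing is symmetric. Its absolute value does not depend on the extensions, and we write it $|S(\chi,\eta)|$.

**Lemma.**

1. *The number $|G_n|\,S(\tilde\chi,\tilde\eta)$ is a cyclotomic integer.*
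2. *We have $|S(\chi,\eta)|\le1$. Equality holds if and only if $\tilde\chi(\alpha,\beta)=S(\tilde\chi,\tilde\eta)\,\overline{\tilde\eta(\beta,\alpha)}$ for all commuting pairs of degrees $(m,n)$.*
3. *For $\rho\in X_1$ and $x\in G_m$, we have $\overline{\rho(x\phi,\phi^m)}=\rho(\mathrm N_mx)$. The functions $\rho\circ\mathrm N_m$ are orthonormal, and the matrix $\big(S(\tilde\chi,\rho)\big)_{\chi\in X_m,\,\rho\in X_1}$ is unitary.*

*Proof.* Part (1) follows from (1.2.1). By (1.1.1), each of the functions $\tilde\chi(\alpha,\beta)$, $\tilde\eta(\beta,\alpha)$ has norm one, so (2) is the Cauchy–Schwarz inequality.

If $x=a^{-1}F(a)$, then $x\phi=a^{-1}\phi a$ and $a\phi^ma^{-1}=(\mathrm N_mx)^{-1}\phi^m$. This gives the formula in (3). Normalizing $\beta=\phi$ shows that the functions $\overline{\rho(\beta,\alpha)}$ form an orthonormal basis of the functions on classes of pairs of degrees $(m,1)$. Normalizing $\alpha=\phi^m$ shows that the $\tilde\chi(\alpha,\beta)$ form another. $\square$

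**1.3.** The next argument is that of [6, 5.3–5.5].

**Lemma.** *Let $H$ be a closed, connected, $F$-stable subgroup of $G$. Let $\tau$ be a character of $H_1$, and let $f$ be a class function on $H_m\rtimes\langle\phi\rangle$ with $f(x\phi)=\tau(\mathrm N_mx)$ for $x\in H_m$. Then*
$$(\mathrm{Ind}\,f)(x\phi)=(\mathrm{Ind}\,\tau)(\mathrm N_mx),\qquad x\in G_m.$$

*Proof.* The group $\Gamma$ acts on $G/H=\Gamma/H\langle\phi\rangle$. For a commuting pair of degrees $(m,1)$, we have
$$(\mathrm{Ind}\,f)(\alpha,\beta)=\sum_{gH\in(G/H)^{\langle\alpha,\beta\rangle}}f(g^{-1}\alpha g,\,g^{-1}\beta g).$$
Indeed, we may take $\alpha=\phi^m$. Its fixed points are then $G_m/H_m$, by Lang's theorem, and this is the usual induction formula. Likewise $(\mathrm{Ind}\,\tau)(\beta,\alpha)$ is a sum over the same cosets. By hypothesis and 1.2 Lemma (3), corresponding terms are complex conjugate. $\square$

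**1.4.** The hypothesis on centralizers enters only through the following.

**Lemma.** *If $G$ is easy, then $S(\tilde\chi,\tilde\chi)=1$ for every $\chi\in X_m$.*

*Proof.* Let $\gamma\in G_m$. The connected group $Z_G(\gamma)^\circ$ is $F^m$-stable and contains $\gamma$. It therefore contains an element $y$ with $\gamma\phi^m=y^{-1}\phi^my$. Since $y$ commutes with $\gamma$, we get $y\phi^my^{-1}=\gamma^{-1}\phi^m$. Thus $\tilde\chi(\gamma\phi^m,\phi^m)=\chi(\gamma^{-1})$, and (1.2.1) gives the result. $\square$

## 2. A trace formula

We fix some characters and study their pairings with $X_m$ as $m$ varies.

**2.1.** A *progression* is the set of positive integers in a residue class. A *power sum* on a progression is a function $f(m)=\sum_ic_i\nu_i^m$, the sum being finite, with $c_i\in\mathbb C$ and $\nu_i\in\mathbb C^\times$. Periodic functions are power sums. Call $f$ *integral* if it is defined for all $m\ge1$ and the $c_i$ lie in $\mathbb Z$. For example, $m\mapsto|G_m|$ is integral.

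Fix a complement $\Lambda$ in $\mathbb C^\times$ to the divisible group of roots of unity. By Vandermonde's determinant, a power sum has a unique finite expansion
$$f(m)=\sum_{\lambda\in\Lambda}f_\lambda(m)\,\lambda^m$$
with periodic *coefficients* $f_\lambda$. If $f$ is integral, then $f_\lambda(m)=\sum_\zeta n_\zeta\zeta^m$, for integers $n_\zeta$ and roots of unity $\zeta$.

**Lemma.** *Suppose a progression is partitioned into finitely many parts, each the set of common zeros of finitely many power sums. Each part is then a finite union of progressions.*

*Proof.* The Skolem–Mahler–Lech theorem says that the zero set of a power sum differs by a finite set from a finite union of progressions. So, for a suitable modulus, all large members of each residue class lie in a single part. A power sum that vanishes at all large members of a progression vanishes on the whole of it. $\square$

**2.2.** A *word* of length $2s\ge2$ is a sequence $w=(\tilde\eta_1^{\,\epsilon_1},\dots,\tilde\eta_{2s}^{\,\epsilon_{2s}})$, where $\eta_i\in X_{n_i}$ and the $\epsilon_i$ are signs with $\sum\epsilon_in_i=0$. For $\chi\in X_m$, put
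$$Q_w(\chi)=\prod_{\epsilon_i=+}S(\tilde\chi,\tilde\eta_i)\prod_{\epsilon_i=-}\overline{S(\tilde\chi,\tilde\eta_i)} .$$
The condition on the signs makes this independent of the choice of $\tilde\chi$.

Let $P_\chi$ be the matrix, indexed by $X_1\times X_1$, with entries
$$P_\chi(\rho,\rho')=S(\tilde\chi,\rho)\,\overline{S(\tilde\chi,\rho')}.$$
By 1.2 Lemma (3), the $P_\chi$ with $\chi\in X_m$ are mutually orthogonal projections of rank one, with sum $1$. Put $\Delta_\chi=|G_m|D_\chi^2$ and
$$M_w(m)=\sum_{\chi\in X_m}\Delta_\chi^{\,s}\,Q_w(\chi)\,P_\chi .$$

**Proposition.** *The entries of $M_w$ are integral power sums.*

*Proof.* For $\eta\in X_n$, consider the element
$$z(\tilde\eta)=\sum_{\beta\in G_m\phi^n}\tilde\eta(\beta,\phi^m)\,\beta$$
of $\mathbb C[\Gamma_m]$. It commutes with $G_m$, so it acts as a scalar in the representation $\tilde\chi$. By (1.2.1), the scalar is $D_\chi S(\tilde\chi,\tilde\eta)$. The adjoint $z(\tilde\eta)^*$ acts by the conjugate scalar.

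Let $z_i$ be $z(\tilde\eta_i)$ or its adjoint, according to the sign $\epsilon_i$. The product
$$z=z_1\cdots z_{2s}\,z(\rho)\,z(\rho')^*$$
is central in $\mathbb C[G_m]$. If $e$ is a primitive central idempotent of that algebra, then $z(\rho)e$ equals both $e\,z(\rho)$ and $F(e)\,z(\rho)$. It therefore vanishes unless $F(e)=e$. So the coefficient of $1$ in $z$ is
$$|G_m|\sum_{\chi\in X_m}D_\chi^{2s}\,Q_w(\chi)\,P_\chi(\rho,\rho').\tag{2.2.1}$$
Multiplying by $|G_m|^{s-1}$ gives the entry of $M_w(m)$ at $(\rho,\rho')$. It is thus enough to show that (2.2.1) is an integral power sum.

Identify $\mathbb C$ with $\overline{\mathbb Q}_{\ell_0}$, for a prime $\ell_0\ne p$. The Lang covering $a\mapsto a^{-1}F^n(a)$ of $G$ has group $G_n$ and commutes with $F$. Together with $\tilde\eta$, it defines a local system $\mathcal L(\tilde\eta)$ on $G$ over $\mathbb F_q$, with finite monodromy. The trace of Frobenius at a point $x=a^{-1}F^n(a)$ of $G_m$ is
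$$\tilde\eta(a\phi^ma^{-1})=\tilde\eta(x\phi^n,\phi^m).\tag{2.2.2}$$

Append $\rho^+$ and $\rho'^{\,-}$ to the word. Let $Y\subset G^{2s+2}$ be defined by $\prod_i(x_i\phi^{n_i})^{\epsilon_i}=1$. The left side is a product of terms $F^j(x_i)^{\pm1}$ with $j\in\mathbb Z$. Applying a large power of $F$ shows that $Y$ is a closed subvariety defined over $\mathbb F_q$.

Form the external product of the $\mathcal L(\tilde\eta_i)$, dualizing those with negative sign. The coefficient of $1$ in $z$ is the sum of its Frobenius traces over $Y(\mathbb F_{q^m})$. By Grothendieck's trace formula, this is an integral power sum. $\square$

## 3. Bounding the periods

We match the sets $X_m$ along progressions, and show that matched characters pair perfectly when $G$ is easy.

**3.1.** We begin with a finiteness property.

**Lemma.** *Let $\chi$ and $\eta$ range over $\bigcup_mX_m$.*

1. *For each word $w$, the set of values $Q_w(\chi)$ is finite. In particular, there are only finitely many matrices $P_\chi$.*
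2. *One number field $E$ contains the entries of all the $P_\chi$ and all the numbers $|S(\chi,\eta)|^2$.*

*Proof.* The group $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ permutes characters and their extensions, compatibly with $S$. On cyclotomic numbers it commutes with complex conjugation. By 1.2 Lemma, all conjugates of $Q_w(\chi)$ have absolute value at most $1$, and $Q_w(\chi)\prod_i|G_{n_i}|$ is an algebraic integer. The degree of $Q_w(\chi)$ over the field of values of the $\tilde\eta_i$ is at most $|X_m|=|X_1|$. Only finitely many numbers have these three properties, and (1) follows.

Let $E$ be generated by the entries of the $P_\chi$. The map $\chi\mapsto P_\chi$ is injective on each $X_m$. Hence $\mathrm{Gal}(\overline{\mathbb Q}/E)$ fixes every $\chi$, and so every $|S(\chi,\eta)|^2$. $\square$

**3.2.** Put $\mathcal B_m=\{P_\chi:\chi\in X_m\}$. For $P\in\mathcal B_m$, let $\chi(P,m)$ be the corresponding character and put $\Delta_P(m)=\Delta_{\chi(P,m)}$.

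**Lemma.** *There is an integer $L\ge1$ such that $\mathcal B_m$ depends only on $m$ modulo $L$. On each progression modulo $L$, each $\Delta_P$ is a power sum and each function $m\mapsto Q_w(\chi(P,m))$ is periodic.*

*Proof.* Write $M_{\rho\rho'}$ for the matrix attached to the word $(\rho^+,\rho'^{\,-})$. For $\chi\in X_m$, orthogonality gives
$$\sum_{\rho,\rho'}\overline{P_\chi(\rho,\rho')}\,M_{\rho\rho'}(m)=\Delta_\chi P_\chi .$$
So the $M_{\rho\rho'}(m)$ have the same span as $\mathcal B_m$. This span is an algebra of dimension $|X_1|$, with $\mathcal B_m$ as its set of primitive idempotents.

Only finitely many sets $\mathcal B$ occur as $\mathcal B_m$. For each of them, $\mathcal B_m=\mathcal B$ if and only if every $M_{\rho\rho'}(m)$ lies in the span of $\mathcal B$. This condition is the vanishing of finitely many power sums, so 2.1 Lemma provides $L$.

Next, put
$$M(m)=\sum_\rho M_{\rho\rho}(m)=\sum_{P\in\mathcal B_m}\Delta_P(m)\,P.\tag{3.2.1}$$
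Then $\Delta_P=\mathrm{tr}(PM)$ is a power sum. Finally, $Q_w(\chi(P,m))=c$ if and only if $\mathrm{tr}(PM_w)-c\Delta_P^{\,s}$ vanishes at $m$. Finitely many values $c$ occur, and 2.1 Lemma applies again. $\square$

The coefficients of the $\Delta_P$ take finitely many values, all algebraic. Enlarge $L$ so that they are constant on each progression modulo $L$, and enlarge $E$ to contain them.

**3.3.** The period of $Q_w$ may depend on $w$. For the words we need, it does not.

**Proposition.** *One may replace $L$ by a multiple so that, for every $n$ and every $\eta\in X_n$, the number $|S(\chi(P,m),\eta)|$ depends on $m$ only modulo $L$.*

*Proof.* Take $w=(\tilde\eta^{\,+},\tilde\eta^{\,-})$. By 3.2 Lemma, the coefficient of $\lambda^m$ in $M_w(m)$ is
$$\sum_{P\in\mathcal B_m}(\Delta_P)_\lambda(m)\,|S(\chi(P,m),\eta)|^2\,P.\tag{3.3.1}$$
Let $f(m)$ be an entry of this matrix. Its values lie in $E$, and $|f|\le C$ for a constant $C$ independent of $\eta$ and $\lambda$.

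By 2.2 Proposition, $f(m)=\sum n_\zeta\zeta^m$ with $n_\zeta\in\mathbb Z$. The mean of $|f|^2$ is $\sum n_\zeta^2$, so at most $C^2$ roots of unity occur. They are permuted by $\mathrm{Gal}(\overline{\mathbb Q}/E)$, so each has degree at most $C^2$ over $E$. There are finitely many such roots of unity, and we make $L$ divisible by their orders.

The matrix (3.3.1) now has period $L$. Multiply it by $P$, take the trace, and choose $\lambda$ with $(\Delta_P)_\lambda\ne0$. $\square$

We fix this $L$. Taking $\eta=\chi(P,n)$ and using 1.4 Lemma, we obtain:

**Corollary.** *If $G$ is easy and $m\equiv n\pmod L$, then $|S(\chi(P,m),\chi(P,n))|=1$ for all $P\in\mathcal B_n$.*

## 4. Basic congruence

In this section $G$ is easy. We show that the numbers $Q_w(\chi)$ are algebraic integers, working one prime at a time.

**4.1.** Let $\ell$ be any prime, possibly $p$, and let $|\ |_\ell$ be an extension to $\mathbb C$ of the $\ell$-adic absolute value. If $f$ is a power sum on a progression containing $m$, put
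$$\|f\|_m=\max_\lambda|f_\lambda(m)|_\ell .$$
This is the Gauss norm of the element $\sum f_\lambda(m)[\lambda]$ of $\mathbb C[\Lambda]$. It is ultrametric and, since $\Lambda$ is torsion-free, multiplicative. It is unchanged if $f$ is restricted to a smaller progression containing $m$.

**Lemma.**

1. *If $g(m)=f(rm)$, then $\|g\|_m=\|f\|_{rm}$.*
2. *If $f$ is integral, then $\|f\|_m\le1$. Moreover, $\|f\|_m=1$ if and only if $\|f\|_{\ell m}=1$.*
3. *The function $o(m)=|G_m|$ satisfies $\|o\|_m=1$.*
4. *We have $\|\Delta_P\|_m\le1$, and $\|\Delta_P\|_m^{\,s}\,|Q_w(\chi(P,m))|_\ell\le1$ for every word $w$ of length $2s$.*

*Proof.* Part (1) holds because $\lambda\mapsto\lambda^r$ is injective on $\Lambda$. In (2), the $f_\lambda(m)$ are cyclotomic integers with $f_\lambda(m)^\ell\equiv f_\lambda(\ell m)$ modulo $\ell$. In (3), the integral power sum $o$ has a single term of largest absolute value, namely $q^{m\dim G}$. So one of its coefficients takes values in the roots of unity.

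In (4), the power sums $\Delta_P$ and $\Delta_P^{\,s}Q_w$ are roots of the characteristic polynomials of $M$ and $M_w$ respectively. These polynomials are monic, and their coefficients are integral power sums. $\square$

**4.2.** We first treat degrees that are sufficiently divisible by $\ell$.

**Proposition.** *If $n$ is divisible by the $\ell$-part of $L$, then $\|\Delta_P\|_n=1$ for all $P\in\mathcal B_n$.*

*Proof.* Let $R$ be the progression of $n$ modulo $L$. Choose a power $r>1$ of $\ell$ congruent to $1$ modulo the prime-to-$\ell$ part of $L$. Then $rR\subset R$. For $m\in R$, write $\chi_m=\chi(P,m)$ and $D(m)=D_{\chi_m}$.

Let $\mathcal L=\mathcal L(\tilde\chi_n)$, with trace function $t_m$ on $G_m$. Let $m\in R$. By (2.2.2), 3.3 Corollary and 1.2 Lemma (2), $t_m(x)$ equals $\overline{\tilde\chi_m(x\phi^n)}$ times a constant of absolute value one. So (1.1.1) gives
$$\sum_{\substack{x,y\in G_m\\ xy^{-1}=g}}t_m(x)\,\overline{t_m(y)}=D(m)\,\overline{\chi_m(g)},\qquad g\in G_m.\tag{4.2.1}$$

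Consider the variety
$$Y=\{(x_i,y_i)\in(G\times G)^r:\ x_1y_1^{-1}\cdots x_ry_r^{-1}=1\},$$
with the local system $(\mathcal L\boxtimes\mathcal L^\vee)^{\boxtimes r}$. The cyclic permutation $c$ of the $r$ factors acts on both, and commutes with $F$. Let $Z(m)$ and $Z'(m)$ be the alternating traces of $F^m$ and $cF^m$ on the cohomology with compact support.

Triangularize $F$ and $c$ together. Each eigenvalue $\omega$ of $c$ has $\ell$-power order, so $|1-\omega|_\ell<1$. Hence
$$\|Z-Z'\|_n<1.\tag{4.2.2}$$

We compute both traces for $m\in R$. As an element of $\mathbb C[G_m]$, the function (4.2.1) is $D(m)^2$ times the central idempotent of $\chi_m$. By the trace formula, $Z(m)$ is the coefficient of $1$ in its $r$-th power:
$$Z(m)=|G_m|\,D(m)^{2r-2}.$$

The map $cF^m$ is the Frobenius map of another rational structure on $Y$ [9, 3.3], so the trace formula applies to it as well. Its fixed points correspond to the pairs $(x,y)\in G_{rm}\times G_{rm}$ for which $g=xy^{-1}$ satisfies
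$$g\,F^m(g)\cdots F^{(r-1)m}(g)=1.$$
The local term at such a point is $t_{rm}(x)\overline{t_{rm}(y)}$. By Lang's theorem, these $g$ are the elements $h^{-1}F^m(h)$ with $h\in G_{rm}$, each obtained $|G_m|$ times. Using (4.2.1) in degree $rm$, and then (1.1.2), we get
$$Z'(m)=\frac{D(rm)}{|G_m|}\sum_{h\in G_{rm}}\overline{\chi_{rm}(h^{-1}\phi^mh\phi^{-m})}=\frac{D(rm)^2}{|G_m|}\,|\tilde\chi_{rm}(\phi^m)|^2 .$$
Now $|S(\chi_{rm},\chi_m)|=1$, by 3.3 Corollary. Evaluating the identity of 1.2 Lemma (2) at the pair $(\phi^{rm},\phi^m)$ gives $|\tilde\chi_{rm}(\phi^m)|=\chi_m(1)$. Thus
$$Z'(m)=|G_m|\,D(rm)^2/D(m)^2 .$$

Since $\Delta_P=oD^2$, we have two identities of power sums on $R$:
$$o(m)^{r-2}Z(m)=\Delta_P(m)^{r-1},\qquad o(rm)\,\Delta_P(m)\,Z'(m)=o(m)^2\Delta_P(rm).$$
The coefficients of $\Delta_P$ are constant on $R$, so $\|\Delta_P\|_{rn}=\|\Delta_P\|_n\ne0$. The second identity and 4.1 Lemma give $\|Z'\|_n=1$. By (4.2.2), $\|Z\|_n=1$. The first identity now gives $\|\Delta_P\|_n=1$. $\square$

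**4.3.** We descend to arbitrary degrees.

**Theorem.** *For every word $w$ and every $\chi\in X_m$, the number $Q_w(\chi)$ is zero or a root of unity. Moreover, $\|\Delta_P\|_m=1$ for all $P\in\mathcal B_m$ and all $\ell$.*

*Proof.* By (3.2.1), the integral power sum $\det M$ equals $\prod_P\Delta_P$ on each progression modulo $L$. By 4.2 Proposition, $\|\det M\|_{\ell^jm}=1$ for large $j$. Part (2) of 4.1 Lemma gives $\|\det M\|_m=1$. Part (4) then gives $\|\Delta_P\|_m=1$ for each $P$, and $|Q_w(\chi)|_\ell\le1$.

This holds for every $\ell$ and every choice of $|\ |_\ell$, so $Q_w(\chi)$ is an algebraic integer. Its conjugates have absolute value at most $1$, and Kronecker's theorem applies. $\square$

## 5. Stabilizers in unit groups

Let $A$ be a nonzero $\mathfrak o$-algebra with finitely many elements. Let $J$ be its radical and put $U=1+J$. Subalgebras are assumed to contain $1$. We determine the stabilizer in $A^\times$ of a character of $U$, under a condition on $q$ that is removed in 6.4.

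**5.1.** We use two known theorems.

*Glauberman's correspondence* [15, Ch. 13]. Let a finite solvable group $K$, of order prime to $p$, act on a finite $p$-group $V$. There is a canonical bijection between the $K$-stable irreducible characters of $V$ and the irreducible characters of the fixed subgroup $V^K$. It commutes with the automorphisms of $V$ that normalize the image of $K$.

*Borevich's theorem* [3]. Let $k$ be a field with at least seven elements, and let $H$ be a subgroup of $\mathrm{GL}_t(k)$ containing the diagonal matrices. Then $H$ normalizes the subgroup generated by the diagonal matrices and by the elementary matrices $e_{ij}(x)$ that lie in $H$.

**5.2.** The passage to matrices in the next proof is related to the induction functors of Crisp, Meir and Onn [8].

**Proposition.** *Suppose that $q\ge7$ and that $q-1$ has an odd prime factor $t$. For any irreducible character $\eta$ of $U$, the stabilizer of $\eta$ in $A^\times$ is $B^\times$, for a subalgebra $B$ containing $J$.*

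*Proof.* Put $V=1+\mathrm M_t(J)$. Let $T\subset\mathrm{GL}_t(\mathfrak o)$ be the group of diagonal matrices whose entries are $(q-1)$-th roots of unity. It acts on $V$ by conjugation, and $V^T=U^t$. Let $\theta$ be the $T$-stable character of $V$ corresponding to $\eta\boxtimes\dots\boxtimes\eta$, and let $\Sigma$ be its stabilizer in $\mathrm{GL}_t(A)$.

The group $\Sigma$ contains $V$ and $T$. By equivariance, it contains the permutation matrices, and
$$\mathrm{diag}(a_1,\dots,a_t)\in\Sigma\iff\text{every }a_i\text{ fixes }\eta.\tag{5.2.1}$$

Let $\zeta\in\mathfrak o^\times$ have order $t$. The matrix $\mathrm{diag}(\zeta^i)$ and the cyclic permutation matrix generate a group $K$ of order $t^3$, which fixes $\theta$. The group $V^K$ consists of the scalar matrices with entry in $U$. The matrix $\Phi=(\zeta^{ij})\in\mathrm{GL}_t(\mathfrak o)$ normalizes $K$ and centralizes $V^K$. By equivariance of the correspondence for $K$, it fixes $\theta$.

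The group $\mathrm{GL}_t(\mathbb F_q)\subset\mathrm{GL}_t(A)/V$ acts on the characters of $V$. The stabilizer of $\theta$ in this group contains all monomial matrices. It also contains the image of $\Phi$, which does not normalize the diagonal group. By Borevich's theorem, it contains a nontrivial elementary matrix, and hence all elementary matrices.

Define
$$B=\{x\in A:\ e_{12}(x)\in\Sigma\}.$$
This additive group contains $J$ and the image of $\mathfrak o$. It is unchanged if $(1,2)$ is replaced by another pair of distinct indices. The commutator of $e_{12}(x)$ and $e_{23}(y)$ is $e_{13}(xy)$, so $B$ is a subalgebra.

If $a\in A^\times$ fixes $\eta$, conjugating $e_{12}(1)$ by $\mathrm{diag}(a^{\pm1},1,\dots,1)$ shows that $a\in B^\times$. Conversely, if $b\in B^\times$, then $\mathrm{diag}(b,b^{-1},1,\dots,1)$ is a product of elementary matrices over $B$. By (5.2.1), $b$ fixes $\eta$. $\square$

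## 6. Consequences

We deduce the Lifting Theorem from 4.3, and then make it explicit for unit groups.

**6.1.** *Proof of the Lifting Theorem.* Apply 4.3 Theorem to the word $(\rho^+,\rho^-)$. It shows that $|S(\chi,\rho)|$ is $0$ or $1$, for all $\chi\in X_m$ and $\rho\in X_1$. The unitary matrix of 1.2 Lemma (3) is therefore monomial, and the condition $|S(\rho_m,\rho)|=1$ defines a bijection $\rho\mapsto\rho_m$ from $X_1$ to $X_m$. By 1.2 Lemma, this condition is equivalent to an identity
$$\tilde\rho_m(x\phi)=u\,\rho(\mathrm N_mx),\qquad x\in G_m,$$
with $|u|=1$, and then $u=S(\tilde\rho_m,\rho)$.

Let $w$ consist of $2m$ copies of $\rho^+$ and two copies of $\tilde\rho_m^{\,-}$. By 1.4 Lemma, $Q_w(\rho_m)=u^{2m}$. So $u$ is a root of unity. Taking $x=1$ shows that $u$ lies in the field of $m$-th roots of unity, whence $u=\pm\zeta$ with $\zeta^m=1$. Changing the extension removes $\zeta$. This proves (1) and (2).

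For (3), fix $n$ and let $f$ be the $(\rho,\rho)$ entry of $M_w$, where $w=(\tilde\rho_n^{\,+},\tilde\rho_n^{\,-})$. The projection $P_{\rho_m}$ is the diagonal matrix unit at $\rho$, so
$$f(m)=\Delta_{\rho_m}\,|S(\rho_m,\rho_n)|^2 .$$
By 4.3 Theorem, $|S(\rho_m,\rho_n)|$ is $0$ or $1$, and it equals $\|f\|_m$ for every prime $\ell$. By 4.1 Lemma (2), it is unchanged when $m$ is multiplied by a prime. It equals $1$ when $m=n$, and hence for all $m$.

If $n$ divides $m$, the pairing $S(\tilde\rho_m,\tilde\rho_n)$ is the same whether formed relative to $F$ or to $F^n$. So $\rho_m$ is the lift of $\rho_n$. $\square$

**6.2.** We record a way of recognizing lifts.

**Lemma.** *Let $G$ be easy, let $\chi\in X_m$ and let $\tau$ be a character of $G_1$. If $\tilde\chi(x\phi)=u\,\tau(\mathrm N_mx)$ for all $x\in G_m$, with $|u|=1$, then $\tau$ is irreducible and $\chi=\tau_m$.*

*Proof.* By 1.2 Lemma (3), $\tau$ has norm one and $|S(\chi,\tau)|=1$. $\square$

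So lifting commutes with inflation and with automorphisms defined over $\mathbb F_q$. It also commutes with tensor product, restriction and induction among easy groups, whenever the resulting character in degree $m$ is irreducible. For induction, this uses 1.3 Lemma.

**6.3.** Return to the algebra $A$ of section 5. For an $\mathfrak o$-module $C$, write $C_m=C\otimes_{\mathfrak o}\mathfrak o_m$ and $C_\infty=\bigcup_mC_m$. Put $U_m=1+J_m$. The radical of $A_m$ is $J_m$.

We use Greenberg's construction. Write $A$ as a sum of cyclic modules. Teichmüller coordinates identify $A_\infty$ with an affine space over $\mathbb F_q$, on which the ring operations are morphisms of perfect varieties. Thus $A_\infty^\times$ is a perfect affine group. Passing to a finitely generated Hopf subalgebra containing the coordinates, we may view it as a linear algebraic group $G$ with $G_m=A_m^\times$.

A submodule of $A_\infty$ is the homomorphic image of a connected algebraic group, so it is closed and irreducible. The centralizer of an element of $G$ is open in such a submodule, and hence connected. So $G$ is easy. The same holds for its closed subgroups $1+J_\infty$ and $B_\infty^\times$, where $B$ is a subalgebra. Since centralizers are connected, $\mathrm N_mx$ represents the unique class of $A^\times$ that is conjugate in $A_m^\times$ to $xF(x)\cdots F^{m-1}(x)$.

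Taking $A=\mathrm M_n(\mathfrak o/\mathfrak p^e)$ for all $e$, we obtain:

**Corollary.** *The identity of the Lifting Theorem defines a bijection between the classes of irreducible smooth representations of $\mathrm{GL}_n(\mathfrak o)$ and the Galois-stable classes of irreducible smooth representations of $\mathrm{GL}_n(\mathfrak o_m)$. It is transitive in $m$.*

**6.4.** Fix an odd prime $t\ne p$. Call $m$ *large* if $q^m>9$ and $t$ divides $q^m-1$. Every positive integer has a large multiple, and multiples of large integers are large.

**Proposition.** *Let $\eta$ be an irreducible character of $U$. There is a subalgebra $B$ of $A$, containing $J$, such that $B_m^\times$ is the stabilizer of $\eta_m$ in $A_m^\times$ for every $m\ge1$.*

*Proof.* Let $\Sigma_m$ be that stabilizer. Transitivity and equivariance of lifting give
$$\Sigma_m=\Sigma_{m'}\cap A_m^\times\quad\text{whenever } m\mid m'.\tag{6.4.1}$$
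Let $m$ be large. By 5.2 Proposition, $\Sigma_m$ is the unit group of an $\mathfrak o_m$-subalgebra containing $J_m$. As $q^m>2$, that subalgebra is spanned by its units. It is therefore determined by $\Sigma_m$, and is $F$-stable. By Galois descent, it equals $B_m$ for a unique subalgebra $B$ of $A$.

By (6.4.1), $B$ is the same for all large $m$. Applying (6.4.1) to a large multiple gives the assertion for arbitrary $m$. $\square$

**6.5.** We now obtain the standard form.

**Theorem.** *Let $\pi$ be an irreducible representation of $A^\times$. There exist a subalgebra $B$ of $A$, an irreducible representation $\kappa$ of $B^\times$ and an irreducible representation $\sigma$ of $(B/\mathrm{rad}\,B)^\times$ such that, for every $m\ge1$, the lift $\kappa_m$ is irreducible on $1+\mathrm{rad}\,B_m$ and*
$$\pi_m\cong\mathrm{Ind}_{B_m^\times}^{A_m^\times}\,(\kappa_m\otimes\sigma_m).$$
*In particular, $\pi\cong\mathrm{Ind}_{B^\times}^{A^\times}(\kappa\otimes\sigma)$.*

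*Proof.* We use induction on $|A|$. Let $\eta$ be an irreducible constituent of $\pi|U$, and let $B$ be given by 6.4 Proposition.

Suppose first that $B\ne A$. By Clifford theory, $\pi$ is induced by an irreducible representation $\tau$ of $B^\times$ whose restriction to $U$ is a multiple of $\eta$. On the coset $U_m\phi$, the character $\tilde\tau_m$ is then a nonzero multiple of $\tilde\eta_m$. So $\tau_m$ contains $\eta_m$. Since $B_m^\times$ is the stabilizer of $\eta_m$, the representation of $A_m^\times$ induced by $\tau_m$ is irreducible. By 6.2, it is $\pi_m$. We conclude by applying the inductive hypothesis to $\tau$.

Now suppose that $B=A$, so that each $\eta_m$ is stable under $A_m^\times$. We construct $\kappa$.

Let $m$ be large. The group $A_m^\times/U_m$ is a product of general linear groups over fields with more than nine elements. The corresponding special linear groups are perfect and have trivial Schur multiplier [25]. Their product has index prime to $p$. So the obstruction to extending $\eta_m$ vanishes on a Sylow $p$-subgroup of $A_m^\times/U_m$. It vanishes on the other Sylow subgroups because $U_m$ is a $p$-group. Thus $\eta_m$ extends to $A_m^\times$.

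The linear characters of $A_m^\times/U_m$ have order prime to $p$, while $\eta_m(1)$ is a power of $p$. So exactly one extension $\kappa^{(m)}$ has determinant of $p$-power order. By uniqueness, it is $F$-stable.

Fix a large $n$, and define $\kappa$ by $\kappa_n=\kappa^{(n)}$. We claim that $\kappa_m$ extends $\eta_m$ for every $m$. Let $m'$ be a common multiple of $m$ and $n$. By 6.2, applied to restriction, $\kappa^{(m')}$ is the lift of some extension of $\eta_n$ to $A_n^\times$. That extension differs from $\kappa_n$ by a linear character of $A_n^\times/U_n$. Such a character factors through the determinants, so its lift is its composite with the norm and is again linear. Therefore $\kappa_{m'}$ extends $\eta_{m'}$. By 6.2 and transitivity, $\kappa_m$ extends $\eta_m$, as claimed.

Clifford theory gives $\pi\cong\kappa\otimes\sigma$, with $\sigma$ an irreducible representation of $A^\times/U$. It also shows that $\kappa_m\otimes\sigma_m$ is irreducible. By 6.2, this is $\pi_m$. $\square$

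**6.6.** Write $|J|=q^j$ and $A/J=\prod_i\mathrm M_{n_i}(\mathbb F_{q^{d_i}})$. The *order polynomial* of $A$ is
$$O_A(x)=x^j\prod_i\prod_{k=0}^{n_i-1}\big(x^{d_in_i}-x^{d_ik}\big).$$
We have $|A_m^\times|=O_A(q^m)$ whenever $m$ is prime to the $d_i$.

**Corollary.**

1. *Every irreducible representation of $A^\times$ has dimension $f(q)$, for a monic divisor $f$ of $O_A$ in $\mathbb Z[x]$.*
2. *Given $e_1,\dots,e_n$, there is a finite set of monic polynomials in $\mathbb Z[x]$ whose values at $q$ include, for every $\mathfrak o$, the dimensions of all irreducible representations of $\mathrm{Aut}_{\mathfrak o}\big(\bigoplus_i\mathfrak o/\mathfrak p^{e_i}\big)$.*
3. *Every irreducible smooth representation of $\mathrm{GL}_n(\mathfrak o)$ has dimension*
$$q^b\ \frac{(q-1)(q^2-1)\cdots(q^n-1)}{\prod_i\prod_h\,(q^{f_ih}-1)},$$
*for integers $b\ge0$, $f_i\ge1$ and partitions $\nu_i$ with $\sum_if_i|\nu_i|\le n$. Here $h$ runs over the hook lengths of $\nu_i$.*

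*Proof.* Take $B,\kappa,\sigma$ as in 6.5 Theorem. The integer $O_B(q^m)$ divides $O_A(q^m)$ for infinitely many $m$, so $O_B$ divides $O_A$.

The irreducible representations of the group of $\mathbb F_q$-points of an easy unipotent group have dimension a power of $q$. This is due to Boyarchenko [4], and to Isaacs [16] for algebra groups. So $\dim\kappa=q^a$, with $q^a\le|\mathrm{rad}\,B|$.

Put $\bar B=B/\mathrm{rad}\,B$. By Green's formula [12], $\dim\sigma=g(q)$, where $g$ is a monic divisor of $O_{\bar B}$ and $O_{\bar B}/g$ is a power of $x$ times $\prod_i\prod_h(x^{f_ih}-1)$. Here $\sum_if_i|\nu_i|$ is the rank of the algebraic group $B_\infty^\times$.

The polynomial $f=x^ag\,O_A/O_B$ proves (1). Part (2) follows, because the order polynomial of $\mathrm{End}_{\mathfrak o}\big(\bigoplus_i\mathfrak o/\mathfrak p^{e_i}\big)$ depends only on the $e_i$. For (3), take $A=\mathrm M_n(\mathfrak o/\mathfrak p^e)$ and note that the rank of $B_\infty^\times$ is at most $n$. $\square$

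## References

1. C.A.M. André, A.L. Branco Correia and J. Dias, *Shintani descent for standard supercharacters of algebra groups*, arXiv:2401.09309.
2. N. Avni, B. Klopsch, U. Onn and C. Voll, *Similarity classes of integral $\mathfrak p$-adic matrices and representation zeta functions of groups of type $A_2$*, Proc. London Math. Soc. 112 (2016).
3. Z.I. Borevich, *Description of the subgroups of the general linear group that contain the group of diagonal matrices*, Zap. Nauchn. Sem. LOMI 64 (1976).
4. M. Boyarchenko, *Characters of unipotent groups over finite fields*, Selecta Math. 16 (2010).
5. M. Boyarchenko and V. Drinfeld, *A motivated introduction to character sheaves and the orbit method for unipotent groups in positive characteristic*, arXiv:math/0609769.
6. C.J. Bushnell and G. Henniart, *Explicit local Jacquet-Langlands correspondence: the non-dyadic wild case*, arXiv preprint, September 2017.
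7. C.J. Bushnell and P.C. Kutzko, *The admissible dual of GL(N) via compact open subgroups*, Ann. of Math. Studies 129, 1993.
8. T. Crisp, E. Meir and U. Onn, *A variant of Harish-Chandra functors*, J. Inst. Math. Jussieu 18 (2019).
9. P. Deligne and G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
10. T. Deshpande, *Shintani descent for algebraic groups and almost characters of unipotent groups*, Compositio Math. 152 (2016).
11. T. Deshpande, *Character sheaves on neutrally solvable groups*, arXiv:1604.05458.
12. J.A. Green, *The characters of the finite general linear groups*, Trans. Amer. Math. Soc. 80 (1955).
13. A. Gyoja, *Liftings of irreducible characters of finite reductive groups*, Osaka J. Math. 16 (1979).
14. Z. Halasi, *On the characters and commutators of finite algebra groups*, J. Algebra 275 (2004); *On the characters of the unit group of DN-algebras*, J. Algebra 302 (2006).
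15. I.M. Isaacs, *Character theory of finite groups*, Academic Press, 1976.
16. I.M. Isaacs, *Characters of groups associated with finite algebras*, J. Algebra 177 (1995).
17. N. Kawanaka, *On the irreducible characters of the finite unitary groups*, J. Math. Soc. Japan 29 (1977).
18. R.E. Kottwitz, *Base change for unit elements of Hecke algebras*, Compositio Math. 60 (1986).
19. S. Lipman, *Unipotent groups with trivial $\mathbb L$-packets are easy*, arXiv:2512.13556.
20. U. Onn, *Representations of automorphism groups of finite $\mathfrak o$-modules of rank two*, Adv. Math. 219 (2008).
21. T. Shintani, *Two remarks on irreducible characters of finite general linear groups*, J. Math. Soc. Japan 28 (1976).
22. T. Shoji, *Shintani descent for algebraic groups over a finite field, I*, J. Algebra 145 (1992).
23. P. Singla, *On representations of general linear groups over principal ideal local rings of length two*, J. Algebra 324 (2010).
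24. A. Stasinski and S. Stevens, *The regular representations of $\mathrm{GL}_N$ over finite local principal ideal rings*, Bull. London Math. Soc. 49 (2017).
25. R. Steinberg, *Generators, relations and coverings of algebraic groups, II*, J. Algebra 71 (1981).
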